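\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}\newcommand{\bA}{\mathbb{A}}\newcommand{\hZ}{\widehat{\Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\hX}{\widehat{\Xi}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\ASL}{\operatorname{ASL}}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Directions in thin shells]{Poisson statistics for directions of affine lattice points in thin shells, and rigidity of shear-invariant point processes}
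\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any affine lattice in dimension $d\geq3$. We prove that the directions of its points in a shell of radius $T$ and thickness $T^{-\gamma}$ converge, on the scale of the mean spacing, to a Poisson point process, for all $\gamma$ in an interval to the right of $\frac{d-1}{d+1}$. This threshold is sharp, and no Diophantine condition is needed. The proof uses correlations of order at most three. The higher ones are replaced by a rigidity argument for self-joinings of point processes that are invariant under quadratic shears.
\end{abstract}
\maketitle

\section{Introduction}

Many arithmetic point sets are believed to look, on the scale of their mean spacing, like independent random points. For deterministic sets this can sometimes be confirmed for the pair correlation, but rarely for statistics that involve all correlations, such as the probability that a small disc is empty. In this paper we establish the full Poisson law for the directions of lattice points in thin spherical shells.

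Let $\cL_\xi=\cL+\xi$ be an affine lattice of unit covolume in $\R^d$, and put
$$\cP_{T,\tau}=\{y\in\cL_\xi: T\leq\|y\|\leq T+\tau\}.$$
For $\sigma>0$ and $\upsilon\in\mathbb S^{d-1}$, let $\cN_{T,\tau}(\sigma,\upsilon)$ be the number of $y\in\cP_{T,\tau}$ whose direction $y/\|y\|$ lies in the disc with centre $\upsilon$ and volume $\sigma/(T^{d-1}\tau)$. The part of the shell above this disc has volume asymptotic to $\sigma$. Set $\gamma_d=\frac{d-1}{d+1}$. A shell of thickness $T^{-\gamma_d}$ has volume of the order of Landau's error term for lattice points in a ball.

\begin{thm}\label{main}
For each $d\geq3$ there is $\delta>0$ with the following property. Let $\cL_\xi$ be any affine lattice of unit covolume, and let $T^{-\gamma_d-\delta}\leq\tau(T)\leq T^{-\gamma_d+\delta}$. If $\tau T^{\gamma_d}\to0$, then
\begin{equation}\label{poisson}
\lim_{T\to\infty}\lambda\{\upsilon:\cN_{T,\tau}(\sigma,\upsilon)=k\}=\frac{\sigma^k}{k!}e^{-\sigma}\qquad(k=0,1,2,\ldots)
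\end{equation}
for all $\sigma>0$ and all absolutely continuous probability measures $\lambda$ on $\mathbb S^{d-1}$. If $\tau T^{\gamma_d}\not\to0$, then \eqref{poisson} fails for the uniform measure.
\end{thm}

We in fact prove convergence of the whole rescaled point process. The theorem applies, for instance, to $\Z^3$ and $\tau=T^{-1/2-\delta}$, with no average over the radius.

Marklof and Str\"ombergsson \cite{MS} determined the limit distribution of directions in shells whose thickness is proportional to $T$. It has polynomial tails. Its pair correlation is nevertheless Poissonian for suitable shifts, as was shown by El-Baz, Marklof and Vinogradov \cite{EMV} for $d=2$ and by Kim and Marklof \cite{KM} in general. Our sets are blocks of consecutive terms of the sequence studied in \cite{KM}. Theorem \ref{main} locates the block length at which all local statistics become Poissonian.

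At the other extreme, Bourgain, Rudnick and Sarnak \cite{BRS} conjectured random behaviour for the integer points on a single sphere. Our result falls short of this: $\delta$ is small, and we do not compute it. We also obtain no rate of convergence, and the method does not cover $d=2$.

Complete Poisson laws are known for lattice points on most circles \cite{KL}, for sequences of logarithmic growth \cite{LT}, for strips around curves with infinitely many random parameters \cite{Si}, and for random lattices of growing dimension \cite{So}. In these settings one can evaluate correlations of every order. Sets of polynomial size in a fixed dimension have so far allowed access to only finitely many. Examples are Hille's recent theorem on the pair correlation of $\alpha n^2$ \cite{Hi}, and the variance of the number of lattice points in a randomly shifted shell \cite{CLM,CGG}. The exponent $\gamma_d$ also appears in \cite{CGG}.

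Our approach is to study the symmetries of a limit process. It goes back in spirit to work of Papangelou \cite{Pa} and Kallenberg \cite{Ka} on stationary line processes; Kallenberg's lattice example shows that invariance under linear shears does not force Poisson statistics. We combine it with the Furstenberg--Zimmer structure theory \cite{Zi} and with Ratner's idea \cite{Ra} of following two nearby orbits until they separate.

Section \ref{secLimit} reduces Theorem \ref{main} to a limit theorem for sheared random lattices and an equidistribution estimate. Sections \ref{secSpace} and \ref{secProp} construct a limit process and establish its basic properties. In Section \ref{secRigid} we show that a non-Poissonian limit gives rise to a process with very few self-joinings. The main lemma in Section \ref{secMain} leads to a contradiction in Section \ref{secProof}. The equidistribution estimate is proved in Section \ref{secEqui}.

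\section{Limit distribution}\label{secLimit}

Put $n=d-1$, and let $\mu$ be the Haar probability measure on the space $X$ of affine lattices of unit covolume. We use column vectors.

\begin{thm}\label{shear}
Let $d\geq3$ and let $\Lambda$ have law $\mu$. As $b\to\infty$, the random set
$$\{(u,x+b\|u\|^2):(u,x)\in\Lambda\}\subset\R^n\times\R$$
converges in distribution to the Poisson process of intensity one.
\end{thm}

Let $a_r=\operatorname{diag}(r^{-1},\ldots,r^{-1},r^n)$.

\begin{prop}\label{equi}
There are $c>0$ and $l$, depending only on $d\geq3$, such that for $r^{d+1-c}\leq T\leq r^{d+1+c}$ and smooth $f$ supported in a fixed compact subset of $X$,
$$\int_{\SO(d)}f\big(a_r(k\cL_\xi-Te_d)\big)\,dk=\int f\,d\mu+O(\|f\|_{C^l}\,r^{-c}).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Put $r=\tau^{-1/n}$ and $b=r^{d+1}/(2T)$. Then $b^{\pm1}\ll T^{O(\delta)}$, and $b\to\infty$ exactly when $\tau T^{\gamma_d}\to0$. Write $a_r(ky-Te_d)=(u,x)$ and $v=x+b\|u\|^2$. For bounded $(u,v)$, Taylor expansion gives
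$$\|y\|=T+\tau(v+o(1)),$$
and the first $n$ coordinates of $ky/\|y\|$ are $\frac rT(u+o(1))$.

Apply Proposition \ref{equi} to $\exp(-\sum\varphi(u,v))$ times a fixed cutoff on $X$, where $\varphi\geq0$ is smooth and compactly supported. The $C^l$ norm is $O((1+b)^{O(1)})$, so the error tends to zero if $\delta$ is small. If $b\to\infty$, Theorem \ref{shear} shows that the points $(u,v)$ converge to a Poisson process. Restricting to $0\leq v\leq1$ gives \eqref{poisson} for uniform $\lambda$. If $\lambda$ has a continuous density, any limit law is invariant under translations in $u$ and absolutely continuous with respect to the Poisson law. It equals the latter by ergodicity. General $\lambda$ follow by approximation.

If $b$ is bounded along a subsequence, we obtain as a limit the number of points of $\Lambda$ in a fixed region with nonempty interior. Lattices with a vector of length $1/k$ give this variable a polynomial lower bound for its tail, so it is not Poissonian.
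\end{proof}

\section{The space of affine lattices}\label{secSpace}

We pass to the ad\`eles in order to gain symmetries. Let $g$ be Haar distributed in $\ASL_d(\bA)/\ASL_d(\Q)$, and consider $g\Q^d\subset\bA^d$. We use two known facts.

\begin{itemize}
\item[(S1)] For $k\leq d$, the affinely independent $k$-tuples in $g\Q^d$ have Haar measure as their intensity \cite{We}. Conditionally on two given points, the law is the homogeneous measure of their stabiliser, a copy of $\ASL_{d-1}(\bA)/\ASL_{d-1}(\Q)$.
\item[(S2)] For $k\geq2$, the matrix coefficients of $\SL_k(\Q_2)$ on $L^2_0(\ASL_k(\bA)/\ASL_k(\Q))$ vanish at infinity, uniformly over unit vectors fixed by a given open subgroup. See \cite{COU} for functions of the linear part, and the relative property (T) estimates in \cite{Oh} for their orthogonal complement.
\end{itemize}

Put
$$C=\hZ^n,\quad D=\bA_f/\hZ=\Q/\Z,\quad\cM=\R^n\times C,\quad\Delta=\R\times D,\quad Y=\cM\times\Delta.$$
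Points of $Y$ are written $y=(u,z,v,t)$. Let $\Xi_b$ consist of the points $(u,z,x+b\|u\|^2,t\bmod\hZ)$, where $((u,x),(z,t))\in g\Q^d$ and $z\in C$. Its part with $t=0$ projects to the set in Theorem \ref{shear}. Let $\Xi$ be the limit in distribution along a sequence $b_j\to\infty$. It suffices to prove that $\Xi$ is Poisson.

By (S1), $\Xi$ has intensity $dy$ and its second factorial moment measure is at most $dy\,dy'$. Hence its points have distinct $u$-coordinates, and its averages under translation in $v$ converge almost surely to $dy$.

For $\psi:\cM\to\Delta$ define the shear $T_\psi(m,s)=(m,s+\psi(m))$. Let $H$ be the group of maps $h(z)=h_0+\sum z_ih_i$ with $h_i\in D$. Let $\cH$ be the product of $H$ with the real affine functions of $u$, acting by shears. Let $\cG$ be generated by the proper Euclidean motions in $u$, the translations in $z$, and the shears by real quadratic polynomials in $u$. It normalises $\cH$.

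The law of $\Xi$ is invariant under $\cH$ and $\cG$. Except for the quadratic shears, these are symmetries of each $\Xi_b$. For symmetric $S$, the map
$$(u,x)\mapsto\big((1+S/b)u,\ x/\det(1+S/b)\big)$$
induces in the limit the shear by $2u\cdot Su+\|u\|^2\tr S$, and this is an arbitrary quadratic form. By (S2), the ergodic theorem for $H$ holds uniformly in $b$, so $\Xi$ is $H$-ergodic.

The following observation will be used twice. Suppose a process has almost surely uniform density, and is invariant under shears by a space $A$ of polynomials. Consider $k$-tuples for which the evaluations at $u_1,\ldots,u_k$ are linearly independent on $A$. Then
\begin{equation}\label{kpoint}
\text{the intensity of these $k$-tuples is the product of the intensities.}
\end{equation}
Indeed, $A$ translates their $v$-coordinates independently. By the ergodic theorem, their intensity is therefore the expectation of the limit of $(2V)^{-k}$ times the count over $|v_i|\leq V$.

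Finally we introduce a Radon transform. For $U\in L^2(C\times\hZ)$ and affine $\bar h:C\to\hZ$ put
$$\cR U(\bar h)=\int_CU(z,-\bar h(z))\,dz.$$
Characters have mutually orthogonal images. A character of order $q$ in the last variable has image of norm at most $q^{-n/2}$, and only finitely many of these images are nonzero. So $\cR$ is compact. In particular
\begin{equation}\label{small}
\|\cR U\|_2^2=o(s)\qquad\text{if }0\leq U\leq1,\quad s=\textstyle\int U\to0.
\end{equation}
Throughout, $M$ runs through the factorials and $H_M=\{h\in H:Mh=0\}$. Multiplication by $M$ identifies $M^{-1}\Z/\Z$ with $\hZ/M\hZ$. We write $\bar t=Mt$ and $\bar h=Mh$.

\section{Properties of the limit process}\label{secProp}

A \emph{system} is an ergodic probability preserving action of $\cH$. A \emph{coupling} is an $\cH$-invariant joining. A \emph{weighted process} $w$ is a random measure on $Y$ obtained from a copy of $\Xi$, in some system, by conditional expectations onto factors and $L^2$ limits. Let $w_u$ be its restriction to the fibre over $u$. Each $w_u$ has mass at most one. For fixed $\varphi\in C_c(Y)$, the squares $w(\varphi)^2$ are uniformly integrable over all $w$. A \emph{mark} is a bounded $\cH$-invariant function $\chi(\omega,y)$ of the sample point and of $y$.

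\begin{lem}\label{pair}
Let $\zeta=\chi w$ and $\zeta'=\chi'w'$ be marked weighted processes on a system. The averages of $\zeta$ under translation in $v$ converge to $\E\zeta$. Off $\{u=u'\}$ we have $\E(\zeta\otimes\zeta')=\E\zeta\otimes\E\zeta'$. On $\{u=u'\}$ we have $z=z'$ almost everywhere for $w\otimes w'$.
\end{lem}
\begin{proof}
The averages of $w$ converge to $dy$. So those of $\zeta$ converge to a measure with a bounded density $\varrho(\omega;u,z,t)$. For bounded $B\subset\cM$ let $Z(\omega)=\int_B\varrho(\omega;u,z,0)$. On $H_M$, the function $h\mapsto Z(T_h\omega)$ is $\cR U(\bar h)$ with $U$ bounded. A fixed $h_0$ has $\bar h_0\to0$ as $M\to\infty$. By compactness of $\cR$, the mean square over $H_M$ of $Z(T_{h+h_0}\omega)-Z(T_h\omega)$ tends to zero uniformly. Taking expectations shows that $Z$ is invariant, hence constant.

The second claim follows as in \eqref{kpoint}, by the mean ergodic theorem. If $z\neq z'$, the elements of $H$ fixing $y$ move $t'$ through an infinite set. Since $w'_u$ has finite mass, the third claim follows.
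\end{proof}

The translate of $w'_u$ by $-(v,t)$ is an invariant function of $(\omega,y)$, which we call the \emph{profile} of $w'$ at $y$. Using functions of profiles as marks, we obtain the following. Let $f_u,f'_u$ be functions of $u$ and of the fibres over $u$ of some marked weighted processes, bounded by a multiple of the mass of these fibres in a compact set. Then
\begin{equation}\label{cov}
\E\sum_{u\neq u'}f_uf'_{u'}=\E\sum_uf_u\ \E\sum_uf'_u .
\end{equation}
Moreover, the part of $w$ carried by fibres of mass zero is deterministic.

Fix a dense sequence $\varphi_i$ in $C_c(Y)$, and put $\|\zeta\|^2=\sum c_i\E\,\zeta(\varphi_i)^2$ with rapidly decreasing $c_i>0$.

\begin{lem}\label{cont}
Let $\zeta,\zeta'$ be marked weighted processes on two systems. In a coupling, regard $\|\zeta-\zeta'\|$ and the covariances of $\zeta(\varphi),\zeta'(\varphi')$ as functions of the ergodic component. Their laws are continuous under weak convergence of couplings.
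\end{lem}
\begin{proof}
In each component the covariance is $\E\sum_u\zeta_u(\varphi)\zeta'_u(\varphi')$. By \eqref{cov}, the average of this sum over translations $|v|\leq V$ has variance $O(1/V)$. Partition $\R^n$ into cubes $B$ of volume $\epsilon$. By Lemma \ref{pair}, replacing the sum with $\sum_B\zeta(1_B\varphi)\zeta'(1_B\varphi')$ costs $O(\epsilon)$ in $L^1$. So the covariance is approximated, uniformly in the coupling, by finite sums of products of functions on the two systems.
\end{proof}

We recall some structure theory \cite{Zi}. Each factor $\cB$ of a system has a largest distal extension $\overline\cB$, obtained by a transfinite tower of isometric extensions. The operation is monotone and idempotent, and we call $\cB$ \emph{closed} if $\overline\cB=\cB$. Intersections of closed factors are closed. The \emph{square} over $\cB$, that is the relatively independent self-joining, is ergodic if $\cB$ is closed. Conditional expectations onto $\overline\cB$ are unchanged when the ambient system is extended. We write $[w]$ for the closure of the factor generated by $w$.

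\begin{lem}\label{near}
Let $\zeta$ be a $\overline\cB$-measurable marked weighted process and $\epsilon>0$. In the square over $\cB$, the components on which the two copies satisfy $\|\zeta-\zeta'\|<\epsilon$ have positive probability.
\end{lem}
\begin{proof}
The statement holds for the square over $\overline\cB$. Let $\cB_\alpha$ be the first stage of the tower for which it holds. By Lemma \ref{cont} it is an open condition on couplings, so $\alpha$ is not a limit ordinal. Suppose $\alpha=\beta+1$. Condition the square over $\cB_\beta$ on the invariant event that the two points of the isometric fibre are within distance $r$. As $r\to0$ these couplings converge to the square over $\cB_\alpha$, so the statement holds for $\beta$. Hence $\alpha=0$.
\end{proof}

The next proposition contains the arithmetic input.

\begin{prop}\label{nomarks}
In any system containing $\Xi$, every $[\Xi]$-measurable mark agrees on $\Xi$ with a deterministic function of $(u,z)$.
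\end{prop}
\begin{proof}
Subtracting such a function, assume $\E(\chi\Xi)=0$. For $y,y'\in\Xi$ put $K(y,y')=\E[\chi(y)\chi(y')\mid\Xi]$. We claim that
\begin{equation}\label{triple}
\E\sum K(y_1,y_2)K(y_2,y_3)K(y_3,y_1)\Phi(y_1,y_2,y_3)=0
\end{equation}
for continuous $\Phi$ with compact support in the set where $u_1,u_2,u_3$ are not collinear. By (S1) and \eqref{kpoint}, these triples have the same intensity for $\Xi_{b_j}$ and $\Xi$. Their counts are therefore uniformly integrable. The same is true for pairs.

Approximate $K$, in $L^1$ on pairs in a compact set, by a bounded continuous local function $G(\Xi,y,y')$ that depends on the ad\`elic coordinates at a finite level. Average $G$ over the shears $h=a\cdot(\,\cdot-z)$, where $a\in2^{-k}\Z_2^n$ is $2$-adically orthogonal to $z-z'$. These fix $y,y'$ and preserve $K$, so the error does not increase. Since $n\geq2$, they exhaust as $k\to\infty$ a nontrivial unipotent subgroup of a copy of $\SL_{d-1}(\Q_2)$ in the stabiliser of the pair. By (S1) and (S2), for large $k$ the averaged function of $\Xi_{b_j}$ is close to its conditional mean $g_j(y,y')$ given the two ad\`elic points, uniformly in $j$.

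Nearby pairs with the same value of $\|u-u'\|$ differ by a small symmetry of $\Xi_{b_j}$. So on each cell of a fine partition, $g_j$ is close to a bounded function $\kappa_j(\|u-u'\|)$. By Lemma \ref{pair}, $K$ integrates to zero against every deterministic function of the pair. After a further small change we may thus assume that $\kappa_j\to0$ weakly. Bounded radial functions with fixed compact support in $\R^n$, $n\geq2$, have uniformly decaying Fourier transforms. Hence convolution with $\kappa_j$ tends to zero in operator norm. By (S1), the analogue of \eqref{triple} for the $\kappa_j$ tends to zero. This proves the claim.

Restrict $K$ to the points with $|v|\leq V$ and $(u,z,t)$ in a compact set. It is a positive semidefinite matrix, so $(\tr K^2)^2\leq\tr K\tr K^3$. Nearly collinear triples form a small proportion of all triples. By \eqref{triple} and the ergodic theorem, $V^{-3}\tr K^3\to0$. Thus $V^{-2}\tr K^2\to0$, and $K$ vanishes off the diagonal.

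Now take the square over $\Xi$ and apply Lemma \ref{pair} to the mark $\chi\chi'$. The second moment of its density is a sum of $K^2$ over pairs, so this density vanishes. Hence $\chi\Xi$ and $\chi'\Xi$ are uncorrelated in almost every component. Lemma \ref{near} gives $\chi\Xi=0$.
\end{proof}

\section{Rigidity of couplings}\label{secRigid}

From now on suppose that $\Xi$ is not Poisson. Fix $\varphi\in C_c(Y)$ with $0\leq\varphi\leq\frac12$ and $\E\prod_{y\in\Xi}(1-\varphi(y))\neq e^{-\int\varphi}$. For a weighted process put
$$F(w)=e^{-w(\varphi)}\prod_u(1-w_u(\varphi))e^{w_u(\varphi)},\qquad\Theta(w)=\E\sum_uw_u(\varphi)^{3/2}.$$
Then $\E F(\Xi)\neq F(dy)$. The following is a Lindeberg type replacement estimate.

\begin{lem}\label{replace}
For each $\kappa>0$ there is $\epsilon>0$ such that, if $\cB$ is closed, $w'=\E[w\mid\cB]$ and $\|w(\varphi)-w'(\varphi)\|_2\leq\epsilon$, then
\begin{equation}\label{adm}
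|\E F(w)-\E F(w')|\leq\kappa\,(\Theta(w)-\Theta(w')).
\end{equation}
\end{lem}
\begin{proof}
Put $a_u=w'_u(\varphi)$, $b_u=w_u(\varphi)$, $x_u=(b_u-a_u)/(1-a_u)$ and $\sigma^2=\E\sum x_u^2$. By \eqref{cov}, $\sigma\leq2\epsilon$. With $\beta=\E\sum_{a_u=0}b_u$ we have
$$F(w)=F(w')\,e^{\beta}\prod_u(1-x_u),\qquad\E\Big[\sum_ux_u\Bigm|\cB\Big]=\beta,$$
because the diffuse parts are deterministic. Convexity gives
$$J:=\Theta(w)-\Theta(w')\gg\E\sum_ux_u^2\max(a_u,b_u)^{-1/2}.$$
Fix a small $\eta$. Call $u$ \emph{strong} if $a_u\geq\eta$, a \emph{jump} if $a_u<\eta$ and $b_u>2\eta$, and \emph{weak} otherwise. Then $\sigma^2\ll J$ and $\sigma_0^2:=\E\sum_{\rm weak}x_u^2\ll\eta^{1/2}J$. Below, $o(\cdot)$ refers to $\epsilon\to0$ with $\eta$ fixed.

Let $N$ be the number of $u$ that are not weak. Then $N\leq(w+w')(\varphi)/\eta$, so $N^2$ is uniformly integrable. Summing over these $u$, put $e_1=\sum|x_u|$ and $e_2=\sum_{u\neq u'}|x_ux_{u'}|$. By Cauchy--Schwarz and \eqref{cov},
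\begin{equation}\label{rem}
\E\,e_2\min(1,e_1)\leq\sigma^2\|N\min(1,e_1)\|_2=o(\sigma^2).
\end{equation}
Expand $G=\prod(1-b_u)$ about $G'=\prod(1-a_u)$, the products being over the same $u$. By \eqref{rem} the remainder after second order has mean $o(\sigma^2)$. Since $\E\sum_{\rm jumps}|x_u|\ll\sigma^2/\eta$, \eqref{cov} gives the same bound for the second order terms that contain a jump.

For distinct strong $u,u'$ we have $\E[x_ux_{u'}\mid\cB]=0$. Indeed, the square over $\cB$ is ergodic, and there \eqref{cov} yields
$$\E\sum_{u\neq u'\ \rm strong}\E[x_ux_{u'}\mid\cB]^2=\Big(\E\sum_{\rm strong}x_ux'_u\Big)^2=0.$$
The expansion also shows that $\|G-G'\|_2\ll\sigma$ for small $\epsilon$, with an absolute constant.

Finally, $S=\sum_{\rm weak}x_u-\beta$ has variance $\sigma_0^2$ and mean $O(\sigma^2/\eta)$. The ratios $F(w)/G$ and $F(w')/G'$ lie in $[0,1]$, and
$$F(w)/G=(1-S)F(w')/G'+O\Big(S^2+\sum_{\rm weak}x_u^2\Big).$$
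Multiply the two expansions. The first order terms have total expectation zero, so
$$|\E F(w)-\E F(w')|\ll\sigma\sigma_0+o(\sigma^2)\ll(\eta^{1/4}+o(1))J.\qedhere$$
\end{proof}

Fix $\kappa$ with $\kappa\Theta(\Xi)<|\E F(\Xi)-F(dy)|$, and the corresponding $\epsilon$. Call $w'$ a \emph{reduction} of $w$ if it is $[w]$-measurable, equals $\E[w\mid[w']]$, and satisfies \eqref{adm}. This relation is transitive in any ergodic coupling. By reverse martingale convergence, it passes to the limit of a sequence of successive reductions. Start from $\Xi$, and at each step lower $\|w\|^2$ by at least half of the supremum of the possible amounts. The limit is a reduction $w$ of $\Xi$ with no proper reduction in any system. It is not deterministic, by the choice of $\kappa$. We fix this $w$ and record four properties.

\smallskip
(a) \emph{If $\cB$ is closed and $\|w(\varphi)-\E[w(\varphi)\mid\cB]\|_2\leq\epsilon$, then $w$ is $\cB$-measurable.} To see this, project $w$ alternately onto $\cB$ and $[w]$. The step sizes do not increase, so Lemma \ref{replace} applies to each step. The limit $\E[w\mid\cB\cap[w]]$ is a reduction, and thus equals $w$.

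\smallskip
(b) \emph{Every $[w]$-measurable mark agrees $w$-almost everywhere with a deterministic function of $(u,z)$.} This follows from Proposition \ref{nomarks}, since $[w]\subset[\Xi]$ and $w=\E[\Xi\mid[w]]$.

\smallskip
(c) \emph{The law of $w$ is invariant under an open subgroup of $\cG$.} For $g\in\cG$, the pair $(g\Xi,gw)$ has the same first marginal as $(\Xi,w)$. Join the two pairs independently over this marginal, obtaining $\Xi,w,w^g$. As $g\to1$ this converges to the square over $\Xi$. By Lemma \ref{near} and the uniform approximation in the proof of Lemma \ref{cont}, some component has $\|w-w^g\|$ small. By (a), applied in both directions, $[w]=[w^g]$ there. So $w=\E[\Xi\mid[w]]=w^g$.

\smallskip
(d) By (b), the profile of $w$ at $w$-almost every point is a deterministic finite measure on $\Delta$ depending on $(u,z)$. It is invariant under translation by almost all of its own points. So it is zero or a multiple of Haar measure on a finite subgroup of $D$. By (c) it depends only on $z$ modulo some integer $m_0$.

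\smallskip
Discard the residue classes where the profile is zero, and from now on let $\cM$ denote the union of the others. On each remaining class, read $t$ modulo the finite subgroup. Then $w$ becomes, up to a positive constant on each class, a simple point process $\hX$. It has uniform density on each class and distinct $u$-coordinates. Properties (a)--(c) and the lemmas of Section \ref{secProp} apply to it.

Let $B(\rho)=\{m\in\cM:\|u\|\leq\rho\}$, where $\rho$ is so large that $\|u\|<\rho$ on the support of $\varphi$. In an ergodic self-coupling $(\hX,\hX')$, each point of $\hX$ either has a displacement in $\Delta$ to a point of $\hX'$ in its fibre, or has none. In the latter case we write $\dagger$, the point at infinity of $\Delta$. The \emph{size} of the coupling is the integral over $B(\rho)$ of the mean of $\min(1,|\text{displacement}|)$, where all values outside $\R\times\{0\}$ count as $1$.

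By (a) and (b), there is $s_0>0$ such that in a coupling of size at most $s_0$ the displacement is a deterministic function $\psi:\cM\to\Delta\cup\{\dagger\}$. We call $\psi$ a \emph{partial map}. Couplings can be composed by taking a component of a relative product; finite displacements then add. Furthermore,
\begin{equation}\label{compact}
\text{partial maps of size $\leq s_0$ are compact for local convergence in measure.}
\end{equation}
Indeed, take a weak limit of the couplings. By Lemma \ref{cont}, almost every component has the limiting covariances. Its size is at most $s_0$, so it is a partial map. Vague convergence of the measures $dm\,\delta_{\psi_j(m)}$ to a measure of the same form is convergence in measure.

Say that $S\subset\cM$ \emph{determines} $S'$ if $\hX|_{S'}$ is a function of $\hX|_S$.

\begin{lem}\label{uc}
For large $\rho$ there is $s_1\in(0,s_0)$ such that every $S$ with $|B(\rho)\setminus S|\leq s_1$ determines $\cM$.
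\end{lem}
\begin{proof}
Let $|B(\rho)\setminus S|\leq s_0$, and consider the square over $\hX|_S$. Its components are partial maps. The argument in (d), applied to $\E[\hX\mid\hX|_S]$, shows that the finite values of $\psi(m)$ are uniformly distributed on a finite subgroup of $D$. By (a) and Lemma \ref{near}, the event $I_m=\{\psi(m)=0\}$ has probability $\theta(m)>0$ for almost every $m$.

The event $I_m$ is an invariant equivalence relation on the fibres over $\hX|_S$. By ergodicity, all its classes have conditional measure $\theta(m)$. The same applies to $I_m\cap I_{m'}$. Therefore $1/\theta(m)$ is an integer, and two distinct events $I_m,I_{m'}$ differ in probability by at least $\frac12\min(\theta(m),\theta(m'))$. By separability, $m\mapsto I_m$ takes countably many values. If $E$ is a level set, then $S$ together with any subset of $E$ of positive measure determines $E$.

Take $S=B(\rho)$. For each residue class we obtain $r$ and $\eta>0$ such that $B(r)$ determines a set of positive measure in this class outside $B(r+\eta)$. Now apply the symmetries (c). Every sufficiently large ball determines the concentric ball whose radius is larger by a fixed amount, and so it determines $\cM$. Enlarge $\rho$ accordingly. By \eqref{compact}, partial maps whose size tends to zero then tend to zero on every ball.

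Suppose that no $s_1$ exists. We get non-null sets $E_j=\{\theta\leq\frac12\}$, with measure tending to zero on every ball, no part of which is determined by their complements. They meet $B(\rho)$ in positive measure. Let $E'_j$ be the union of $k_j$ independent random translates of $E_j$, by elements of the unit ball times $m_0C$. Let $p_j(m)$ be the expected number of translates containing $m$. Choose $k_j$ so that $\int_{B(\rho)}(1-e^{-p_j})\to s$, a small positive constant. Each translate has locally small measure, so $1_{E'_j}-(1-e^{-p_j})\to0$ weakly in probability. Fix realisations with this property.

For $S=\cM\setminus E_j'$ we have $\theta\leq\frac12$ on $E'_j$, while all components have size at most $2s$. So if $s$ is small, $E'_j$ has small measure in $B(\rho+3)$. This forces $p_j$ to be bounded on $B(\rho)$, since otherwise it would tend to infinity on some ball of radius $\frac12$ in a residue class. Choose components of size at least $s/3$. By \eqref{compact} they subconverge to a nonzero partial map. On its support the density of $E'_j$ must tend to one, which contradicts the bound on $p_j$.
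\end{proof}

\begin{prop}\label{gap}
There is a finite-dimensional space $A$ of real functions on $\cM$, whose shears preserve the law of $\hX$, such that every ergodic self-coupling of sufficiently small size is the graph of $T_\psi$ for some $\psi\in A$. After enlarging $m_0$, the elements of $A$ are polynomials in $u$ on each residue class. The space $A$ contains the quadratic polynomials and is invariant under proper Euclidean motions.
\end{prop}
\begin{proof}
Let $\cA$ be the group of all real functions whose shears preserve the law. Suppose $\psi_j$ are partial maps of size at most $s_1/2$ that are real outside sets of locally vanishing measure. We claim that any limit $\psi$ lies in $\cA$. For $j'$ much larger than $j$, the differences $\psi_{j'}-\psi_j$ converge to $\dagger$ where $\psi=\dagger$, and to $0$ elsewhere. By Lemma \ref{uc} this limit is zero, which proves the claim.

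In particular $\cA$ is locally compact. It has no nontrivial compact subgroup. By the structure theorem for locally compact abelian groups, it has an open subgroup $A$ that is a finite-dimensional vector space. By (c), $A$ contains the quadratic polynomials and is invariant under translations. So it consists of exponential polynomials that are locally constant in $z$. Rotation invariance and $n\geq2$ force the exponents to vanish.

Let $\psi_j$ be partial maps of size tending to zero, and fix a small $\eta$. Let $\varrho_j(k)$ be the infimum over $a\in A$ of the integral of $\min(1,|k\psi_j-a|)$ over the part of $B(\rho)$ where $\psi_j$ is real. Its increments in $k$ are $o(1)$. If it reached $\eta$ for infinitely many $j$, the claim would give an element of $\cA$ of size $\eta$ at distance $\eta$ from $A$. This is impossible since $A$ is open.

So for large $j$ and every $k$, the map $\psi_j$ is within $1/k$ of an element of $A$ on all of $B(\rho)$ except a set of measure $2\eta$. Let $k\to\infty$. Then $\psi_j$ equals an element of $A$ outside such a set, and hence everywhere by Lemma \ref{uc}.
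\end{proof}

\section{The main lemma}\label{secMain}

We now show that two configurations which are close in a large box remain close, after a small correction, in a box of twice the height.

For large $M$, consider the points with $t\in M^{-1}\Z$. The \emph{class} of such a point is $c=(z,\bar t)\bmod m_0$. Let $A_c$ be the restriction of $A$ to the residue class of $z$. The point defines the hyperplane
$$\mathfrak h(y)=\{P\in A_c:P(u)+v=0\}.$$
Each $\bar h$ selects the classes with $\bar t+\bar h(z)\equiv0\pmod{m_0}$, and $A$ embeds in the product of the corresponding $A_c$. A tuple $(\psi_c)\in\prod A_c$ is \emph{admissible} if each such selection from it lies in $A$. A \emph{correction} is a tuple $g=(g_c)$ of projective transformations of the $A_c$, each selection from which preserves $A$. At scale $L$ we write
$$L^{-1}g_c(Lq)=\frac{\gamma q+a}{1+\ell(q)},$$
suppressing the index $c$.

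Let $\omega,\omega'$ be configurations. A pair $y\in\omega$, $y'\in\omega'$ in the same class has the \emph{label} $(\alpha,\beta)\in\R\times A_c^*$ defined by $\beta(1)=0$ and
$$g_c\mathfrak h(y')=\{P:P(u)+v+\alpha+\beta(P/L)=0\}.$$
Its \emph{displacement at $q$} is $\alpha+\beta(q)$. We call $y'$ a \emph{partner} of $y$ if $t'+h(z')=t+h(z)$ for all $h\in H_M$. If this fails, then among the $h$ with $t+h(z)=0$ at most half have $t'+h(z')=0$.

We say that $\omega$ and $\omega'$ are \emph{$(L,\eta)$-close under $g$} if the following holds. Among the points of $\omega$ with $\|u\|\leq\rho$, $|v|\leq L$ and $t\in M^{-1}\Z$, all but a proportion $\eta$ have a partner with label of norm at most $\eta$.

By the ergodic theorem for $A$, martingale convergence for $H_M$ and Egorov's theorem, there are sets $\Omega_M$ of positive probability on which the following hold uniformly as $L\to\infty$.
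\begin{itemize}
\item The averages of $T_{P+h}\omega$ over $|P|\leq L$ and $h\in H_M$ converge to laws that tend to the law of $\hX$ as $M\to\infty$. The second moments of counts converge likewise.
\item The points equidistribute in $(u,z,v/L,t)$.
\item For each $K$, a vanishing proportion of the points with $t\in M^{-1}\Z$ have another such point within $K/L$ in $u$ and within $K$ in $v$.
\end{itemize}

\begin{lem}\label{step}
There are $\eta\in(0,\frac12)$, $K$ and $M$ such that the following holds for all large $L_0$ and all $L\geq L_0$. Let $\omega,\omega'\in\Omega_M$ be $(L,\eta)$-close under $g$, with $|\gamma-1|+|a|\leq L_0^{-1/2}$ and $|\ell|\leq1$. Then $|\ell|\leq\frac14$. Moreover, $\omega$ and $\omega'$ are $(2L,\eta)$-close under a correction whose parameters at scale $L$ are within $K/L$ of $(\gamma,a,\ell)$.
\end{lem}
\begin{proof}
Take $\eta$ small and $K$ large. If the lemma fails, there are counterexamples with $M\to\infty$ and with $L_0$ as large as we please in terms of $M$. We pass to subsequences freely.

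\smallskip
\emph{Step 1: $\ell\to0$.} Let $\ell_\infty$ be a limit, and let $\mathrm{ev}_u\in A_c^*$ be evaluation at $u$. For a set of $(u,s)$ of positive measure, $\mathrm{ev}_u+s\ell_\infty$ lies in the Zariski closure of the cone of evaluations. So for a set of $u$ of positive measure this variety contains the whole line, and $\ell_\infty$ is tangent to it. That is, $\ell_\infty$ is a combination of the value and the first derivatives at $u$. It therefore kills $\|\cdot-u\|^2$ for these $u$, and hence kills all affine functions. Thus $\ell_\infty=0$.

\smallskip
\emph{Step 2: local couplings.} View the pair $(\omega,g\omega')$ after the shear by $Lq+h$, where $q\in A$ has a smooth density and $h\in H_M$ is uniform. Take the joint limit with $(q,\bar h)$, exhaust $A$, and disintegrate. We obtain couplings $\lambda_{q,\bar h}$. Their marginals are invariant, and on average absolutely continuous with respect to the law of $\hX$. By ergodicity they equal this law.

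Give each point of $\omega$ the smallest label of a partner, in the one-point compactification of the label space. Take the limit of the empirical distribution of $(u,z,v/L,\bar t,\text{label})$. We say that a point \emph{passes through $q$} if $\|u\|\leq\rho$ and $q(u,z)+v/L=0$. We need three facts.

(i) For bounded $U$, the function $q\mapsto\int_{\|u\|\leq\rho}U(u,-q(u))\,du$ lies in $H^1_{\rm loc}(A_c)$. This is a velocity averaging estimate in the sense of \cite{GLPS}. Multiply by a Schwartz function with compactly supported Fourier transform. The term indexed by $u$ then has spectrum within distance $O(1)$ of the line $\R\,\mathrm{ev}_u$. A frequency of length $r$ is reached by a set of $u$ of measure $O(r^{-n})$. Cauchy--Schwarz gains $n/2\geq1$ derivatives.

(ii) Suppose a set of labelled points has limiting density $U$. Then its density at $t=0$, in almost every ergodic component of $\lambda_{q,\bar h}$, is $U(u,z,-q(u,z),-\bar h(z))$. The first moment is immediate. By Lemma \ref{pair}, the second moment is given by pairs with $u\neq u'$. For these, $q(u,z)$ and $q(u',z')$ have a continuous joint density, so the average over $q$ produces the product of the densities. The remaining averages pass to the limit by (i) and the compactness of $\cR$. Hence the variance is zero.

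(iii) Pairs with $u=u'$ in $\lambda_{q,\bar h}$ come from pairs with bounded label. If $\beta$ is bounded and $\alpha\to\infty$, the two points are never in view together. If $\beta\to\infty$, a change $o(1)$ in $q$ translates $v'$ by any given amount while fixing $v$. Such pairs thus contribute a measure invariant under translation of $v'$. It cannot charge $\{u=u'\}$, since each fibre has at most one point.

By the last property of $\Omega_M$, almost every point of $\omega$ belongs to at most one pair with bounded label.

\smallskip
\emph{Step 3: a dichotomy.} Let $(\psi_c)$ be admissible. Call a point through $q$ \emph{exceptional} if it has no partner with bounded label and displacement $\psi_c(u)$ at $q$. We claim that for almost every $q$ the proportion $s$ of exceptional points satisfies
\begin{equation}\label{dich}
s=0\quad\text{or}\quad s\geq s_2,
\end{equation}
where $s_2>0$ depends only on $\hX$.

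By (ii) and \eqref{small}, the exceptional points have small density in $\lambda_{q,\bar h}$ for all $\bar h$ outside a set of measure $o(s)$. For these $\bar h$, compose with the shear by minus the selection from $(\psi_c)$. Proposition \ref{gap} shows that $\lambda_{q,\bar h}$ is the graph of this selection. By (iii) and the remark after the definition of partners, at least half of the $\bar h$ that bring a given exceptional point to $t=0$ lie in the excluded set. Thus $s/2\leq o(s)$, which proves \eqref{dich}.

\smallskip
\emph{Step 4: the displacement at a fixed $q$.} Restrict $q$ to a ball on which $|q|\leq1$ throughout $B(\rho)$. In this step, ``most'' means all but a proportion that tends to zero with $\eta$. By the hypothesis, (ii) and Proposition \ref{gap}, $\lambda_{q,\bar h}$ is the graph of an element of $A$ for most $(q,\bar h)$. Its polynomial on the residue class of $z$ can be read off from the labels at $(z,-\bar h(z))$.

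So for most $q$ we obtain a polynomial-valued function on most of the pairs $(z,\bar t)$. It is mostly unchanged by a random translation $(x,p\cdot x)$, with $x\in m_0C$ and $p\in C$ uniform. The Fourier coefficients of this translation lie in $[0,\frac12]$ at every character that is nontrivial on $m_0\hZ^d$. The function therefore equals a constant $\psi_c(q)$ on most of each class. The tuple $(\psi_c(q))$ is admissible, since every selection occurs. By \eqref{dich}, almost no point through $q$ is exceptional. Let $E$ be the set of these $q$; it fills most of the ball.

\smallskip
\emph{Step 5: $\psi_c$ is a projective vector field.} Note that $\psi_c(q)$ depends only on the image of $q$ in $A_c$, and work in this space. We can recover $\psi_c(q)$ by least squares from the points through $q$ whose label has norm at most one. The coefficients of the resulting linear system lie in $H^1_{\rm loc}$ by (i), and the system is nonsingular for most $q$. So, after shrinking $E$ slightly, $\psi_c$ has almost everywhere a first order Taylor polynomial, which is valid along almost every line. Denote it by $\Pi_i$ at the point $q_i$.

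A point's displacement is an affine function on its hyperplane. By Fubini's theorem, for almost all $q_i,q\in E$ the polynomial $\psi_c(q)-\Pi_i(q)$ vanishes at almost every zero of $q-q_i$ in $\|u\|<\rho$. By Bertini's theorem, a generic element of $A_c$ is irreducible over $\mathbb C$; it also has maximal degree. If $q-q_i$ changes sign in $\|u\|<\rho$, its real zeros there are Zariski dense in its zero set. Hence, for suitable $q_1\neq q_2$ and a set of $q$ of positive measure,
$$\psi_c(q)=\Pi_1(q)+\nu_1(q)(q-q_1)=\Pi_2(q)+\nu_2(q)(q-q_2)$$
with scalars $\nu_i(q)$, simultaneously for all $c$.

Modulo $q_1-q_2$, the map $(\nu_1-\nu_2)(q)(q-q_1)$ is affine. Since $\dim A_c\geq3$, it follows that $\nu_1-\nu_2$ is constant, and then that $\nu_1$ is affine. So on a set of positive measure $\psi_c$ agrees with a projective vector field. Extend it by this formula. Admissibility is a polynomial identity and persists.

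\smallskip
\emph{Step 6: extension to all $q$.} Let $f(q)$ be the proportion of points through $q$ that have no partner whose displacement equals $\psi_c(\cdot)(u)$ on their entire hyperplane. By \eqref{dich} and Fubini's theorem, $f$ takes values in $\{0\}\cup[s_2,1]$ almost everywhere, and vanishes on a set of positive measure. By (i), $f\in H^1_{\rm loc}(A)$. So $f=0$ almost everywhere.

Most labels are at most $\eta$, so the coefficients of $\psi_c$ are bounded in terms of $\hX$ alone. Compose $g_c$, in the coordinate $q=P/L$, with the flow of $\psi_c$ for time $1/L$. This is a correction. Under it, all but a vanishing proportion of the points with $\|u\|\leq\rho$ and $|v|\leq2L$ have a partner with label $o(1)$. This contradicts the choice of the sequence.
\end{proof}

\section{Proof of Theorem \ref{shear}}\label{secProof}

Fix $\eta,M$ and a large $L_0$ as in Lemma \ref{step}, and put $L_j=2^jL_0$. Partition the configurations in a bounded window into countably many small cells. This gives a set $\Omega\subset\Omega_M$ of positive probability, any two elements of which are $(L_0,\eta)$-close under the identity.

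Fix $\omega_0\in\Omega$ and let $\omega\in\Omega$. By induction, Lemma \ref{step} shows that they are $(L_j,\eta)$-close for every $j$, under corrections whose parameters satisfy
$$|\gamma_{j+1}-\gamma_j|+|2a_{j+1}-a_j|+|\ell_{j+1}-2\ell_j|\ll L_j^{-1},\qquad|\ell_j|\leq\tfrac14.$$
Consequently $\gamma_j=\gamma+O(L_j^{-1})$, $a_j=O(j/L_j)$ and $\ell_j=O(L_j^{-1})$.

Fix a class $c$. The transpose of $\gamma$ maps a set of evaluations of positive measure into the Zariski closure of their cone. It therefore preserves this irreducible variety. The Lie algebra of its stabiliser consists of the operators $\alpha(u)+\beta(u)\cdot\nabla$ that preserve $A_c$. We claim that it has dimension at most $(n+1)^2$.

The coefficients $\alpha,\beta$ are polynomials, since $1,u_i\in A_c$. Passing to leading terms, we may assume that $A_c$ is graded and count homogeneous operators. Those of degree $-1$ and $0$ contribute at most $n+n^2+1$. Let $e\geq2$ be the top degree of $A_c$. The sum of the squares of an orthonormal basis of its top part is a multiple of $W=\|u\|^{2e}$. An operator of positive degree kills the top part, so $2\alpha+\beta\cdot\nabla$ kills $W$.

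If the degree is at least two, then $2\alpha+\beta\cdot\nabla$ likewise kills each $\partial_iW$. Hence $\beta\cdot\nabla(u_i/\|u\|^2)=0$ for all $i$, and the operator is zero. If the degree is one and $\alpha=0$, then the flow of $\beta$ preserves spheres. It is also polynomial in time, because the operator is nilpotent on $A_c$. So $\beta=0$. Degree one thus contributes at most $n$, and the claim follows.

Let $L=L_j$ and approximate $\gamma$ to within $1/L$. There are $O(L^{(n+1)^2})$ possibilities. For each of them, the partners in $\omega$ of the points of $\omega_0$ in the class $c$ lie in a prescribed union of $O(L)$ boxes, of side $O(1/L)$ in $u$ and $O(j)$ in $v$.

Put $k=\dim A_c\geq\frac12(n+1)(n+2)$. Since $\omega_0$ is equidistributed, these partners contain $\gg L^k$ tuples of length $k$ with independent evaluations. By \eqref{kpoint}, the expected number of such tuples in the prescribed set is $O((jL^{1-n})^k)$. Markov's inequality gives
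$$\mathbb P(\Omega)\ll j^kL^{(n+1)^2-nk}.$$
For $n\geq2$ the exponent is negative. Letting $j\to\infty$ we get $\mathbb P(\Omega)=0$, a contradiction. Hence $\Xi$ is Poisson. \qed

\section{Proof of Proposition \ref{equi}}\label{secEqui}

We expand in the torus fibre and split the diagonal flow into two parts. A splitting of this kind is used for expanding horospheres by Kim \cite{Ki}. Here the cancellation comes from the curvature of the sphere instead of a Diophantine condition.

Normalise $\|f\|_{C^l}=1$ with $l$ large, and put $R=r^c$. Write
$$f(\Gamma+x)=\sum_{p\in\Gamma^*}\hat f(\Gamma^*,p)e(p\cdot x),\qquad e(x)=e^{2\pi ix}.$$
The coefficients are $O(\|p\|^{-d-2})$ for $p\neq0$, and are Lipschitz under the simultaneous action of $\SL(d,\R)$ on $(\Gamma^*,p)$. The term $p=0$ gives $\int f\,d\mu$ with a power saving, by the effective equidistribution of expanding spheres in the space of lattices. This is the standard consequence of exponential mixing and thickening; see \cite{KlM}. It remains to show that
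$$I=\sum_{m\in\cL^*\setminus0}\int\hat f(a_r^{-1}k\cL^*,a_r^{-1}km)\,e(m\cdot\xi-Tkm\cdot e_d)\,dk\ll R^{-1}.$$

Estimating the volume of a cap gives, for all $Z,\varrho>0$,
\begin{equation}\label{cap}
\sum_{0<\|m\|\leq Z}\operatorname{vol}\{k:\|a_r^{-1}km\|\leq\varrho\}\ll\varrho^nr^{-n}\min(Z,\varrho r^n).
\end{equation}
We may therefore insert smooth cutoffs to $\|a_r^{-1}km\|\leq R$ and $\|m\|\geq r^nR^{-d}$. Then $km$ makes an angle at most $R^{O(1)}r^{-d}$ with $\pm e_d$. We treat the plus sign; the other is identical. Since $T\leq Rr^{d+1}$, we have $T(\|m\|-km\cdot e_d)\ll R^{O(1)}$.

Choose rotations $k_m$ with $k_mm=\|m\|e_d$, and substitute $k\mapsto kk_m$. The sum becomes
$$r^{-nd}\sum_{\|m\|\leq Rr^n}\Psi(a_r^{-1}k_m\cL^*,a_r^{-1}k_mm)\,e(m\cdot\xi-T\|m\|).$$
Here $\Psi\ll R^{O(1)}$, and $\Psi$ is Lipschitz with constant $R^{O(1)}$ under the stabiliser of the line $\R e_d$.

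Let $\eta=R^{-C_1}$ and $s=R^{C_2}$, where $C_1$, $C_2$ and $1/c$ are chosen large in this order. Partition $\R^d$ into $\asymp s^{nd}$ simplicial cones $B$ of angular size $\asymp s^{-d}$. Let $k_B$ rotate a ray of $B$ to $e_d$, and put $g_B=a_s^{-1}k_B$. For $m\in B$ take $k_m$ nearest to $k_B$.

By \eqref{cap} with $s$ in place of $r$, the lattice $g_B\cL^*$ has no nonzero vector shorter than $\eta$, except for a proportion $O(\eta)$ of the cones. We discard these. For the others, choose $h_B=1+O(\eta)$ in $\SL(d,\R)$ such that $h_Bg_B\cL^*$ lies in a fixed set of $\eta^{-O(1)}$ lattices. Assign to $m\in B$ the \emph{type} $(h_Bg_B\cL^*,h_Bg_Bm)$. There are at most $(R/\eta)^{O(1)}(r/s)^{nd}$ types.

If $m\in B$ and $m'\in B'$ have the same type, then $m'=\gamma m$, where $\gamma=(h_{B'}g_{B'})^{-1}h_Bg_B$ is an automorphism of $\cL^*$. The matrix $a_s^{-1}k_{m'}\gamma k_m^{-1}a_s$ is $1+O(\eta)$ and preserves $\R e_d$. Conjugation by $a_{r/s}^{-1}$ does not expand such matrices. So $\Psi$ varies by $O(\eta R^{O(1)})$ on each type. Cauchy--Schwarz over the types now gives
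$$|I|^2\ll R^{-2}+\frac{(R/\eta)^{O(1)}}{(rs)^{nd}}\sum_{B,B'}\Big|\sum_me\big(T(\|\gamma m\|-\|m\|)+(m-\gamma m)\cdot\xi\big)\Big|.$$
The outer sum is over pairs of cones with the same lattice. The inner sum is over $m\in B\cap\gamma^{-1}B'$ with $\|m\|,\|\gamma m\|\leq Rr^n$, which is a convex set. The lattice $\cL^*$ has finitely many isometries. The terms where $\gamma$ is one of them contribute $(R/\eta)^{O(1)}s^{-nd}\ll R^{-2}$.

Every other $\gamma$ has norm $s^{O(1)}$ and, by discreteness, distance $\gg1$ from the orthogonal group. The function $\phi(x)=\|\gamma x\|-\|x\|$ is nonzero, even and homogeneous of degree one, so it is not a polynomial on any open set. Fix a finite set of vectors of $\cL^*$ whose fourth powers span the symmetric tensors.

We claim that for each $C_3$ there is $C_4$ such that one of the corresponding fourth derivatives of $\phi$ exceeds $s^{-C_4}$ in modulus, on all of $\{\|x\|\leq R\}$ except a set of measure $O(s^{-C_3})$. Consider the maximum of these derivatives over a ball of radius $s^{-C}$ at distance at least $s^{-C}$ from the origin. Its minimum over all such balls in $\{\|x\|\leq s\}$, and all real matrices with the above bounds, is a positive semialgebraic function of $s$. It is therefore bounded below by a power of $s$. A semialgebraic subset of $\{\|x\|\leq R\}$ of bounded complexity that contains no such ball has measure $O(R^ds^{-C})$. This proves the claim.

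Now split the inner sum into progressions of length $N=r^ns^{-O(1)}$, on each of which the fourth derivative of the phase has constant order of magnitude
$$\Lambda_4=Tr^{-3n}s^{O(1)}=r^{2-2n}s^{O(1)},$$
the exponents $O(1)$ being of either sign. Van der Corput's fourth derivative test \cite{GK} bounds each progression by
$$O\big(N\Lambda_4^{1/14}+N^{3/4}\Lambda_4^{-1/14}\big)\ll Nr^{-1/10},$$
provided $c$ is small. So each inner sum is $O(r^{nd}s^{-C_3})$. There are $O(s^{2nd})$ pairs $B,B'$, and taking $C_3$ large gives $I\ll R^{-1}$. \qed

\end{document}
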